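# Sharp bounds on the number of obstacles needed to trap a water wave

Claude

*Autonomous unpublished manuscript*

**Abstract.** A trapped mode is a free oscillation of finite energy in an unbounded body of water. Such modes are the only obstruction to uniqueness in the linear water-wave problem. We prove that in two dimensions a single obstacle never supports one, whatever its shape, the frequency and the profile of the bottom. The same argument proves the conjecture that every sloshing frequency of a simply connected planar container is simple. We then use Neumann sieves with tuned connectivity to show that both statements are sharp. One submerged baffle can make the fundamental sloshing frequency double, and in three dimensions one submerged body can trap a wave.

## 1. Introduction

Small time-harmonic motions of an ideal fluid under gravity are described by a potential $u$ on the fluid domain $W\subset\{y<0\}$ satisfying

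$$\Delta u=0\ \text{ in }W,\qquad \partial_yu=\nu u\ \text{ on }F,\qquad \partial_nu=0\ \text{ on }\partial W\setminus F. \tag{1.1}$$

Here $F\subset\{y=0\}$ is the free surface, and $\nu>0$ is the squared frequency divided by the acceleration of gravity. When $W$ is unbounded, a nonzero solution of finite energy is called a *trapped mode*. The radiation and diffraction problems have at most one solution exactly when there is no trapped mode [KMV].

The uniqueness question goes back to 1950. John [Jo] proved uniqueness for floating bodies that lie directly below their waterline, and Ursell [Ur] for a submerged circular cylinder. Later criteria cover many other bodies and bottoms, under restrictions on the geometry or the frequency; see [VM, SU, Mc99] and the monograph [KMV].

Uniqueness does not always hold. M. McIver found trapped modes for two floating bodies in the plane [Mc96], and later for two submerged ones [Mc00]. In three dimensions a floating torus can trap a wave [MM], and there is numerical evidence that a submerged torus can too [MP]. To our knowledge, the planar problem has remained open for a single body, and even for an uneven bottom with no body at all.

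When $W$ is bounded, (1.1) is the *sloshing problem*, with eigenvalues $0=\nu_0<\nu_1\le\nu_2\le\cdots$. It has been conjectured that in a simply connected planar container all of them are simple; see [KKM, GP, LPPS]. The first eigenvalue is studied in [KKM]. Simplicity of all sufficiently large eigenvalues is proved in [LPPS] under assumptions on the corners.

Both problems lead to the same question: *how many obstacles does it take to create a degeneracy?* In this paper we answer it. Table 1 summarizes the results.

| Problem | Obstacles | Answer | Previously, to our knowledge |
|---|---|---|---|
| Trapped modes, 2D | 0 or 1 | never | under restrictions |
| Trapped modes, 2D | 2 | possible | [Mc96, Mc00] |
| Trapped modes, 3D | 1, submerged | possible | numerical [MP] |
| Sloshing multiplicity, 2D | 0 | always 1 | partial [KKM, LPPS] |
| Sloshing multiplicity, 2D | 1 | at most 2, attained | |

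*Table 1.*

**Definition 1.1.** A *basin* is a subset of the lower half-plane of one of three kinds.

1. A *container* is a bounded, simply connected Lipschitz domain whose boundary meets $\{y=0\}$ exactly in a segment $[a,b]$, $a<b$.
2. A *layer* is a locally Lipschitz domain bounded by the real axis and by a simple curve in $\{y<0\}$. Outside a bounded set it consists of two horizontal half-strips.
3. *Deep water* is the whole lower half-plane.

In the last two cases we put $a=-\infty$ and $b=+\infty$. We call $a$ and $b$ the *ends*.

An *obstacle* is the closure of a Jordan domain. It either lies in the basin (*submerged*), or does so except for one closed segment of $(a,b)$ (*floating*). A *fluid domain with $h$ obstacles* is a connected, locally Lipschitz domain $W$ obtained by removing $h$ disjoint obstacles from a basin. Its free surface $F$ is what remains of $(a,b)$, and the rest of $\partial W$ is *rigid*.

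We write $E_\nu(W)$ for the space of real weak solutions of (1.1) with $\int_W|\nabla u|^2+\int_Fu^2<\infty$.

**Theorem 1.2.** *Let $W$ be a layer or deep water with $h$ obstacles. For every $\nu>0$,*
$$\dim E_\nu(W)\le\max(0,\,2h-2).$$
*In particular, there are no trapped modes if $h\le1$.*

**Theorem 1.3.** *Let $W$ be a container with $h$ obstacles. For every $\nu>0$,*
$$\dim E_\nu(W)\le\max(1,\,2h).$$
*In particular, all sloshing eigenvalues of a container without obstacles are simple.*

Neither conclusion survives one more obstacle, and the first does not survive one more dimension.

**Theorem 1.4.**

1. *There is a rectangular container with one submerged obstacle for which $\nu_1=\nu_2$.*
2. *There is a layer of constant depth with two submerged obstacles that has a trapped mode.*
3. *There is a submerged solid torus with Lipschitz boundary in $\mathbb R^2\times(-3,0)$ that supports a trapped mode.*

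Part 2 is of the type found in [Mc00]. We include it because one construction gives all three parts.

**Remark 1.5 (Origin of the method).** The construction comes from the work of de Dios Pont, Hsu and Taylor [dDHT] on the hot spots ratio. They weakly disconnect a domain by a wall with channels much longer than they are wide. They then pass to an effective problem and tune the connectivity until two kinds of modes have the same eigenvalue. We do this with three chambers and reach the crossing exactly, using a stability argument in the style of Colin de Verdière [CdV].

The effective problem also suggested Theorems 1.2 and 1.3, as we explain in Section 3. Their proof, however, does not use sieves. It combines the classical Kochin integral $\int e^{-i\nu z}dw$ with an analysis of streamlines. Nodal lines were used earlier in these problems in [Mc99, KKM].

**Remark 1.6.** We do not know whether the dimension bounds are sharp for $h\ge2$. Nor do we know whether a three-dimensional body homeomorphic to a ball can trap a wave.

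**Organization of the paper.** Section 2 proves Theorems 1.2 and 1.3. Section 3 describes the examples and reduces Theorem 1.4 to a statement about a quadratic form. Section 4 solves the effective problem, and Section 5 shows that the sieves converge to it. Section 6 establishes the behavior at the ends that is used in Section 2.

## 2. The upper bound

Fix $\nu>0$ and a nonzero $u\in E_\nu(W)$, and write $z=x+iy$. The proof has three steps.

- Cauchy's theorem gives an inequality along every streamline that encloses no obstacle.
- Streamlines that start near an end at which $u$ vanishes would violate this inequality, so they must enclose an obstacle.
- Streamlines do not cross, so the two ends cannot use the same obstacle.

### 2.1. Streamlines

Weak solutions of Robin problems with bounded coefficients on Lipschitz domains are continuous up to the boundary [Ni]. Hence $u\in C(\overline W)$.

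There is no flux through the rigid boundary, so $u$ has a single-valued harmonic conjugate $v$. Put $w=u+iv$. The boundary conditions say that the trace of $v$ is constant on each component of the rigid boundary, and that

$$v_x=-\nu u\quad\text{on }F. \tag{2.1}$$

This trace is continuous, so $v\in C(\overline W)$.

By (2.1), the function $w'+i\nu w$ is real on $F$. It therefore extends holomorphically across $F$, and so does $w$. If $u$ vanished on an interval of $F$, then so would $w'$, and $u$ would be zero. Thus the zeros of $u$ in $F$ are isolated, and $v$ is not constant on any interval of $F$.

We call an end *quiet* if $u\to0$ as the end is approached along $F$. The following facts are proved in Section 6.

**Lemma 2.1.**

1. *Each end has a neighborhood in $F$ on which $u$ does not take both signs.*
2. *If $W$ is unbounded, both ends are quiet. After adding a constant to $v$, we also have $v\to0$ at infinity.*
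3. *In deep water there are two rays from the origin into $\{y<0\}$ such that, outside a bounded set, $v>0$ on one and $v<0$ on the other.*

Call a number $c$ *regular* if it is nonzero, is not a value of $v$ on the rigid boundary, and is not a critical value of $v$ or of $v|_F$. All but countably many numbers are regular.

For regular $c$, the set $\{v=c\}$ is a compact subset of $W\cup F$. It is a smooth curve whose endpoints are its points on $F$. So each $q\in F$ with $v(q)$ regular is an endpoint of a simple arc $\gamma\subset\{v=v(q)\}$ that returns to $F$ at a different point. We call $\gamma$ the *streamline* from $q$.

Along a streamline we have $dw=du\neq0$, so $u$ is strictly monotone. We define the *deficit* of $\gamma$ by

$$\mathcal D(\gamma):=\int_\gamma(1-e^{\nu y})\,|du|>0 .$$

### 2.2. The streamline inequality

By (2.1),

$$e^{-i\nu z}\,dw=d\big(ue^{-i\nu x}\big)\quad\text{along }F. \tag{2.2}$$

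Let $\gamma$ be a simple arc in $W$ from $p\in F$ to $q\in F$, with $p<q$. Set

$$I(\gamma):=\int_\gamma e^{-i\nu z}\,dw-\big(u(q)e^{-i\nu q}-u(p)e^{-i\nu p}\big).$$

We say that $\gamma$ *encloses* the obstacles lying in the closed region bounded by $\gamma$ and $[p,q]$.

To each obstacle $O_j$ we attach a *period* $I_j\in\mathbb C$.

- If $O_j$ is submerged, $I_j$ is the integral of $e^{-i\nu z}dw$ over a positively oriented loop around $O_j$ alone.
- If $O_j$ is floating, $I_j=I(\gamma_j)$ for an arc $\gamma_j$ enclosing $O_j$ alone.

By Cauchy's theorem and (2.2), the periods do not depend on these choices, and

$$I(\gamma)=\sum_{O_j\text{ enclosed by }\gamma}I_j. \tag{2.3}$$

Each $I_j$ is a real-linear function of $u$. We call $O_j$ *active* if $I_j\ne0$.

**Proposition 2.2.** *Let $\gamma$ be a streamline with endpoints $p,q$ that encloses no active obstacle. Then*
$$u(p)u(q)<0\qquad\text{and}\qquad\mathcal D(\gamma)\le2\min\big(|u(p)|,|u(q)|\big).$$

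*Proof.* By (2.3), $I(\gamma)=0$. Since $dw=du$ on $\gamma$ and $|e^{-i\nu z}|=e^{\nu y}$,

$$\int_\gamma e^{\nu y}|du|\ \ge\ \big|u(q)e^{-i\nu q}-u(p)e^{-i\nu p}\big|\ \ge\ \big||u(q)|-|u(p)|\big|.$$

Monotonicity gives $\int_\gamma|du|=|u(q)-u(p)|$. Subtracting,

$$0<\mathcal D(\gamma)\le|u(q)-u(p)|-\big||u(q)|-|u(p)|\big|.$$

The right side is zero if $u(p)u(q)\ge0$. Otherwise it equals $2\min(|u(p)|,|u(q)|)$. ∎

The next lemma says that a long streamline cannot have a small deficit.

**Lemma 2.3.** *Let $e$ be an end and $U$ a neighborhood of $e$ in $F$. Let $\gamma_n$ be streamlines with one endpoint tending to $e$ and the other outside $U$. Then $\liminf\mathcal D(\gamma_n)>0$.*

*Proof.* We first claim that, for large $n$, the $\gamma_n$ contain subarcs of diameter at least some $\delta>0$ inside a fixed bounded set. In a container this is clear. In a layer, $\gamma_n$ crosses a fixed piece $\{R\le|x|\le R+1\}$.

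In deep water, take $R$ large. The second endpoint of $\gamma_n$ either lies in $[-R,R]$ or lies beyond this interval on the side opposite to $e$. In the latter case $\gamma_n$ crosses both rays of Lemma 2.1(3). Since $v$ is constant on $\gamma_n$, one of these crossings lies in $\{|z|\le R\}$. In both cases $\gamma_n$ crosses the annulus $\{R\le|z|\le R+1\}$, which proves the claim.

Now suppose that $\mathcal D(\gamma_n)\to0$ along a subsequence. After a further extraction, the subarcs converge in the Hausdorff metric to a continuum $K\subset\overline W$ of diameter at least $\delta$, on which $v$ is constant. Since $v$ is not constant on any interval of $F$, the set $K$ contains a point $z_0$ below the real axis.

Let $B\subset\{y<0\}$ be a closed disk centered at $z_0$, of radius less than $\delta/4$. For large $n$, the streamline $\gamma_n$ has a subarc in $B$ joining a point near $z_0$ to $\partial B$. On $B$ the weight $1-e^{\nu y}$ is bounded below. Hence the oscillation of $w$ on these subarcs tends to zero.

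It follows that $w$ is constant on a continuum in $\overline W$ with more than one point. If this continuum meets $W$, then $w$ is constant by the identity theorem. Otherwise it contains a boundary arc. We then extend $w$ across that arc by its constant value and apply Radó's theorem, which again shows that $w$ is constant. A constant solution of (1.1) with $\nu>0$ is zero, so we have a contradiction. ∎

### 2.3. Quiet ends need active obstacles

**Proposition 2.4.**

1. *If an end is quiet, every streamline starting close enough to it encloses an active obstacle.*
2. *If both ends are quiet, there are at least two active obstacles.*

*Proof.* (1) Suppose not. Then there are points $q_n$ tending to the quiet end whose streamlines $\gamma_n$ enclose no active obstacle. Let $U$ be the neighborhood from Lemma 2.1(1). By Proposition 2.2, $u$ has opposite signs at the two endpoints of $\gamma_n$. So for large $n$ the second endpoint lies outside $U$. The same proposition gives $\mathcal D(\gamma_n)\le2|u(q_n)|\to0$. This contradicts Lemma 2.3.

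(2) Since $v$ is not constant on intervals, we can choose $q_n^-\to a$ and $q_n^+\to b$ such that $v(q_n^-)$ and $v(q_n^+)$ are regular and distinct. The corresponding streamlines are disjoint. By part (1), each encloses an active obstacle when $n$ is large.

Suppose there is only one active obstacle. Two disjoint arcs that both enclose it are nested. The endpoints $p_n<p_n'$ of the outer arc $\gamma_n$ then satisfy $p_n\le q_n^-$ and $p_n'\ge q_n^+$. Since both ends are quiet,

$$\mathcal D(\gamma_n)\le\int_{\gamma_n}|du|=|u(p_n')-u(p_n)|\longrightarrow0 .$$

This again contradicts Lemma 2.3. ∎

*Proof of Theorem 1.2.* By Lemma 2.1(2), both ends of a trapped mode are quiet. So a trapped mode has at least two active obstacles, and there is no trapped mode if $h\le1$. For $h\ge2$, the same fact shows that the real-linear map

$$E_\nu(W)\ni u\longmapsto(I_1,\dots,I_{h-1})\in\mathbb C^{h-1}$$

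is injective. ∎

*Proof of Theorem 1.3.* Let $h=0$. There are streamlines starting arbitrarily close to $a$, and there is no obstacle for them to enclose. By Proposition 2.4(1), $u(a)\neq0$ for every nonzero $u\in E_\nu(W)$. Hence $\dim E_\nu(W)\le1$.

For $h\ge1$, Proposition 2.4(2) shows that

$$u\longmapsto\big(u(a),u(b),I_1,\dots,I_{h-1}\big)\in\mathbb R^2\times\mathbb C^{h-1}$$

is injective. ∎

## 3. The lower bound construction

We begin with the heuristic behind both halves of the paper. Divide the fluid into chambers by walls that leave only narrow channels. At low frequency the potential is nearly constant in each chamber. The effective problem lives on a graph: the masses are the sizes of the free surfaces, and the edge weights are the conductances of the channels.

Without an obstacle, the walls must rise from the bottom, and the graph is a path. An eigenvector of a path cannot vanish at an end, so all its eigenvalues are simple. Proposition 2.4(1) shows that this property of the limit holds in every container.

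One obstacle allows an additional channel underneath it, which closes the path into a cycle. We use a triangle and tune its three conductances to produce a double eigenvalue. Some combination of the two modes then does not excite the outermost chamber, so it sends no wave to infinity.

### 3.1. The sieve domains

Fix $d\in\{2,3\}$. We work in the half-plane with coordinates $(r,y)$, $r>0$. From here to the end of Section 5, all integrals and averages over regions of this half-plane or their boundaries carry the weight $r^{d-2}$. For $d=3$, the space $H^1$ is thus that of axially symmetric functions on the solid of revolution.

Let $\beta=(\beta_{01},\beta_{02},\beta_{12})$ range over a compact subset of $(0,\infty)^3$, and let $\epsilon>0$ be small. Put

$$\rho=\big((d-1)\epsilon\beta_{01}\big)^{1/(d-1)},\qquad s_1=\epsilon^2\beta_{12},\qquad s_2=2^{2-d}\epsilon^2\beta_{02}.$$

The obstacle is a floor carrying two thin walls:

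$$O=\big([\rho,2+\epsilon]\times[-2,-1]\big)\cup\big([1,1+\epsilon]\times[-1,-s_1]\big)\cup\big([2,2+\epsilon]\times[-1,-s_2]\big).$$

It is a polygon contained in the open rectangle $\mathcal R=(0,3)\times(-3,0)$. The domain $\Omega=\mathcal R\setminus O$ consists of three chambers,

$$V_1=(0,1)\times(-1,0),\qquad V_2=(1+\epsilon,2)\times(-1,0),\qquad V_0=\mathcal R\setminus\big([0,2+\epsilon]\times[-2,0]\big),$$

joined by three channels,

$$N_{12}=(1,1+\epsilon)\times(-s_1,0),\qquad N_{02}=(2,2+\epsilon)\times(-s_2,0),\qquad N_{01}=(0,\rho)\times(-2,-1).$$

The weighted cross-section of $N_{ij}$ divided by its length is $\epsilon\beta_{ij}(1+O(\epsilon))$. We take $\nu=\epsilon$ and write $F=(0,3)\times\{0\}$.

### 3.2. Reduction to a quadratic form

Let $\chi_0,\chi_1,\dots$ be an orthonormal basis of $L^2(-3,0)$ consisting of eigenfunctions of $-d^2/dy^2$ with $\chi'(-3)=0$ and $\chi'(0)=\epsilon\chi(0)$. The function $\chi_0$ is a hyperbolic cosine, and it is the profile of the propagating wave. For $j\ge1$, $\chi_j$ is a multiple of $\cos k_j(y+3)$, where

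$$k_j\tan3k_j=-\epsilon,\qquad 3k_j\in\big((j-\tfrac12)\pi,\ j\pi\big).$$

Let $K_j$ be the decaying solution of $K''+\frac{d-2}{r}K'=k_j^2K$ with $K_j(3)=1$. Put $t_j=-3^{d-2}K_j'(3)$, so that $0<t_j\le Ck_j$. For $u\in H^1(\Omega)$, let $u_j$ be the coefficients of $u(3,\cdot)$ in the basis $(\chi_j)$, and set

$$T(u)=\sum_{j\ge1}t_ju_j^2 .$$

This nonnegative form is bounded on $H^1(\Omega)$ by the trace theorem. The coefficient of the constant function $1$ along $\chi_j$ is $-\epsilon\chi_j(0)/k_j^2$, so

$$T(1)\le C\epsilon^2. \tag{3.1}$$

Fix $\tau\in\{0,1\}$ and define

$$Q(u)=\int_\Omega|\nabla u|^2-\epsilon\int_Fu^2+\tau\,T(u).$$

**Proposition 3.1.** *For every sufficiently small $\epsilon$, there is a $\beta$ for which $Q$ has Morse index one and a two-dimensional kernel.*

*Proof of Theorem 1.4.* For part 1, take $d=2$ and $\tau=0$. Then $\Omega$ is a rectangular container with one submerged obstacle, and Proposition 3.1 says that $\nu_1=\nu_2=\epsilon$.

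For parts 2 and 3, take $\tau=1$. The kernel of $Q$ contains a nonzero $u$ with $u_0=0$. Extend $u$ to $r>3$ by

$$u(r,y)=\sum_{j\ge1}u_jK_j(r)\chi_j(y).$$

The traces match at $r=3$ because $u_0=0$. In $r>3$ the extension has finite energy and satisfies the equation, the bottom condition and the surface condition. Its contribution to the weak formulation against a test function $\phi$ is $T(u,\phi)$. Since $Q(u,\phi)=0$, it is a weak solution on the whole half-strip with $O$ removed.

For $d=2$, even reflection in $r=0$ gives a trapped mode for $O$ and its mirror image. For $d=3$, rotation about $r=0$ gives a trapped mode for the solid torus swept out by $O$. ∎

## 4. The effective problem

The limiting sizes of the free surfaces of the chambers are

$$m_1=\int_0^1r^{d-2}dr,\qquad m_2=\int_1^2r^{d-2}dr,\qquad m_0=\int_2^3r^{d-2}dr .$$

The effective form on $\mathbb R^3$ is

$$M_0^\beta(A)=\sum_{i<j}\beta_{ij}(A_i-A_j)^2-\sum_im_iA_i^2 .$$

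Put $\bar m=m_0+m_1+m_2$ and $\beta^*_{ij}=m_im_j/\bar m$. Expanding the squares gives

$$M_0^{\beta^*}(A)=-\frac1{\bar m}\Big(\sum_im_iA_i\Big)^2 .$$

This form has index one and a two-dimensional kernel. We now show that this property can be restored after any small perturbation.

**Proposition 4.1.** *Let $\mathcal B\subset(0,\infty)^3$ be a closed ball centered at $\beta^*$. Let $M_\epsilon^\beta$ be quadratic forms on $\mathbb R^3$ that depend continuously on $\beta\in\mathcal B$ and converge uniformly to $M_0^\beta$ as $\epsilon\to0$. Then for every small $\epsilon$ there is a $\beta\in\mathcal B$ for which $M_\epsilon^\beta$ has index one and a two-dimensional kernel.*

*Proof.* Let $\mathbf 1=(1,1,1)$ and $Y=\{A:\sum m_iA_i=0\}$. For every $\beta$, we have $M_0^\beta(\mathbf 1)=-\bar m$, and $\mathbf 1$ is $M_0^\beta$-orthogonal to $Y$. Hence $M_\epsilon^\beta(\mathbf 1)<0$ for small $\epsilon$. Consider the Schur complement

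$$S_\epsilon^\beta(A)=M_\epsilon^\beta(A)-\frac{M_\epsilon^\beta(A,\mathbf 1)^2}{M_\epsilon^\beta(\mathbf 1)},\qquad A\in Y .$$

It converges uniformly to $L(\beta-\beta^*)$, where $L(\beta)$ is the restriction of $\sum\beta_{ij}(A_i-A_j)^2$ to $Y$.

The three linear forms $A_i-A_j$ are pairwise independent on the plane $Y$. Their squares are therefore a basis of the quadratic forms on $Y$, and $L$ is a linear isomorphism.

For small $\epsilon$, the continuous map $\beta\mapsto\beta-L^{-1}S_\epsilon^\beta$ is uniformly close to the constant $\beta^*$, so it sends $\mathcal B$ into itself. By Brouwer's theorem it has a fixed point. There $S_\epsilon^\beta=0$, so $M_\epsilon^\beta$ has rank one. Since $M_\epsilon^\beta(\mathbf 1)<0$, its index is one. ∎

## 5. The Neumann sieve problem

As in [dDHT], we bound the energy from above by interpolating linearly along the channels, and from below by the Cauchy–Schwarz inequality in each channel. Constants in this section are independent of $\epsilon$ and of $\beta\in\mathcal B$.

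For $u\in H^1(\Omega)$, let $A_i$ be the average of $u$ over $V_i$, and let $\mathcal E=\int_\Omega|\nabla u|^2$. A *mouth* is a side that a channel shares with a chamber.

**Lemma 5.1.** *If $\Gamma$ is a mouth on $\partial V_i$, then*
$$\frac1{|\Gamma|}\int_\Gamma|u-A_i|^2\le C\epsilon^{-1/2}\mathcal E. \tag{5.1}$$
*Moreover,*
$$\Big|\int_Fu^2-\sum_im_iA_i^2\Big|\le C\big(\mathcal E+|A|\sqrt{\mathcal E}+\epsilon|A|^2\big). \tag{5.2}$$

*Proof.* The chambers are uniformly Lipschitz, so $\|u-A_i\|_{H^1(V_i)}^2\le C\mathcal E$.

The mouths of $N_{01}$ have measure comparable to $\epsilon$. In dimension at most three, $H^1$ functions have traces in $L^4$, and Hölder's inequality gives (5.1).

The other mouths have measure comparable to $\epsilon^2$ and stay away from the axis. There we use the planar trace inequality with values in $L^8$, and Hölder's inequality again gives (5.1).

The trace inequality also shows that the surface of $V_i$ contributes $m_iA_i^2$ to $\int_Fu^2$, up to the error allowed in (5.2). It remains to estimate the surface above a channel $N\in\{N_{12},N_{02}\}$. Let $\Gamma$ be a mouth of $N$. Integration along vertical and then horizontal segments gives

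$$\int_{F\cap\partial N}u^2\le C\epsilon^{-2}\int_Nu^2+C\epsilon^2\mathcal E,\qquad\int_Nu^2\le C\epsilon\int_\Gamma u^2+C\epsilon^2\mathcal E .$$

Together with (5.1), these show that $\int_{F\cap\partial N}u^2\le C(\epsilon|A|^2+\mathcal E)$. ∎

Since $T\geq0$, estimate (5.2) implies

$$Q(u)\ge(1-C\epsilon)\,\mathcal E-C\epsilon|A|^2. \tag{5.3}$$

So for small $\epsilon$, the form $Q$ is coercive on the subspace $Z=\{u:A=0\}$. For each $A\in\mathbb R^3$ there is then a unique minimizer $u_A$ of $Q$ among functions with averages $A$. It depends linearly on $A$ and is $Q$-orthogonal to $Z$. Define

$$M_\epsilon^\beta(A)=\epsilon^{-1}Q(u_A).$$

For $\phi\in Z$ we have $Q(u_A+\phi)=\epsilon M_\epsilon^\beta(A)+Q(\phi)$. Hence $Q$ and $M_\epsilon^\beta$ have the same index and the same nullity.

**Proposition 5.2.** *For each small $\epsilon$, the form $M_\epsilon^\beta$ depends continuously on $\beta\in\mathcal B$. Moreover, $M_\epsilon^\beta=M_0^\beta+O(\epsilon^{1/4})$, uniformly in $\beta$.*

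*Proof.* Fix $\epsilon$. Changing $\beta$ to a nearby $\beta'$ only moves three sides of the polygon $O$. The two domains are related by a piecewise affine homeomorphism that preserves the axis and the surface and fixes the side $r=3$. It can be chosen to tend to the identity in Lipschitz norm as $\beta'\to\beta$. After pulling back, $Q$ and the three averages vary continuously in norm. By coercivity on $Z$, so does $M_\epsilon^\beta$.

Now let $|A|=1$. Consider the function that equals $A_i$ on $V_i$ and is affine along the length of each channel. Its Dirichlet energy is $\epsilon\sum\beta_{ij}(A_i-A_j)^2+O(\epsilon^2)$. Its surface integral is $\sum m_iA_i^2+O(\epsilon)$. With (3.1), this gives

$$Q(u_A)\le\epsilon M_0^\beta(A)+C\epsilon^2 .$$

By (5.3), the minimizer $u_A$ therefore has $\mathcal E\le C\epsilon$. By (5.1), its average over any mouth on $\partial V_i$ is $A_i+O(\epsilon^{1/4})$. The Cauchy–Schwarz inequality along $N_{ij}$ then gives

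$$\int_{N_{ij}}|\nabla u_A|^2\ge\epsilon\beta_{ij}(A_i-A_j)^2-C\epsilon^{5/4}.$$

By (5.2), $\int_Fu_A^2=\sum m_iA_i^2+O(\epsilon^{1/2})$. Since $T\ge0$, we conclude that $Q(u_A)\ge\epsilon M_0^\beta(A)-C\epsilon^{5/4}$. ∎

Propositions 4.1 and 5.2 prove Proposition 3.1. This completes the proof of Theorem 1.4.

## 6. Asymptotics at the ends

It remains to prove Lemma 2.1. We treat the three kinds of basin in turn.

**Containers.** We use the Courant argument. For each nodal domain $N$ of $u$, the function $u1_N$ belongs to $H^1(W)$ and satisfies

$$\int_W|\nabla(u1_N)|^2=\nu\int_F(u1_N)^2>0 .$$

These functions are mutually orthogonal for both quadratic forms. The sloshing spectrum is discrete, so the min-max principle shows that there are finitely many nodal domains.

Suppose $u$ takes both signs in every neighborhood of an end. Then there is a monotone sequence of points of $F$ at which the sign of $u$ alternates. Each of them borders exactly one nodal domain, so some positive nodal domain $N$ borders infinitely many of them.

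Join two consecutive such points by a simple arc in $N$. This arc separates the points of $F$ between them from the other points of $F$. A negative nodal domain bordering a point in one of these gaps therefore borders no point in another gap. This produces infinitely many nodal domains, a contradiction.

**Layers.** Consider the right end, where the depth is a constant $H$, and expand $u$ in the vertical eigenfunctions. Finite energy excludes the propagating term and the growing terms. So for large $x$,

$$u=\sum_{j\ge1}c_je^{-k_jx}\cos k_j(y+H),\qquad k_j\tan k_jH=-\nu,\qquad 0<k_1<k_2<\cdots.$$

Some $c_j$ is nonzero by analyticity, and $\cos k_jH\neq0$ for every $j$. The first nonzero term determines the sign of $u(x,0)$ for large $x$. Both $u$ and $\nabla u$ tend to zero. If we normalize $v=0$ on the bottom, then $v\to0$ as well. The left end is treated in the same way.

**Deep water.** Choose $R$ such that all obstacles lie in $\{|z|<R\}$. The function $\Phi=w'+i\nu w$ is real on $F$, so it extends by reflection to $\{|z|>R\}$.

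Elliptic estimates on unit squares, together with finite energy, show that $w'$ and $w''$ are square integrable on $\{|z|>R+1,\ y<0\}$. Hence $\Phi'$ is square integrable near infinity, and its Laurent series contains only powers $z^{-j}$ with $j\ge2$. Thus $\Phi$ has a real limit at infinity. We add a constant to $v$ to make this limit zero.

If $\Phi\equiv0$, then $w=Ce^{-i\nu z}$, and $u\in L^2(F)$ forces $u=0$. Therefore

$$\Phi(z)=cz^{-k}\big(1+O(|z|^{-1})\big)$$

for some real $c\ne0$ and some integer $k\ge1$.

Put $g=w+i\nu^{-1}\Phi-\nu^{-2}\Phi'$. Then $g'+i\nu g=-\nu^{-2}\Phi''$. In each of the regions $\{\pm x\ge R+1,\ y\le0\}$, the general solution of this equation is

$$g(z)=C_\pm e^{-i\nu z}+\frac{i}{\nu^2}\int_0^\infty e^{-\nu t}\,\Phi''(z+it)\,dt .$$

Splitting the integral at $t=|z|/2$ shows that it is $O(|z|^{-k-2})$. Since $u\in L^2(F)$, we have $C_\pm=0$. Integrating the equation for $g$ along horizontal segments of bounded length extends the estimate to $|x|\le R+1$. Hence, uniformly in the lower half-plane,

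$$w=-\frac i\nu\,\Phi+\frac1{\nu^2}\,\Phi'+O(|z|^{-k-2})\qquad\text{as }|z|\to\infty .$$

In particular, $w\to0$ at infinity. On $F$ the function $\Phi$ is real, so

$$u(x,0)=-kc\,\nu^{-2}x^{-k-1}\big(1+o(1)\big),$$

which has constant sign near each end. Finally, with $\theta=\arg z$,

$$v=-c\,\nu^{-1}|z|^{-k}\big(\cos k\theta+o(1)\big).$$

So $v$ eventually has opposite signs on the rays $\theta=-\pi/(4k)$ and $\theta=-3\pi/(4k)$. This proves Lemma 2.1. ∎
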